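\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.6em}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\m}{\mathsf m}
\newcommand{\Q}{\mathsf Q}
\newcommand{\Pz}{\mathsf P_0}
\newcommand{\n}{\mathbf n}
\newcommand{\jump}[1]{[\![#1]\!]}
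\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}

\title{On the fluctuating hydrodynamics of a spatially extended\\ thermomechanical Cucker--Smale model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We let the agents of the stochastic thermomechanical Cucker--Smale model move in space and exchange momentum and energy in binary encounters, whose rate is the communication weight. In dimension $d\ge3$, for weights decaying like $|x|^{-\beta}$ with $d+2<\beta<2d$, we derive the linear fluctuating hydrodynamics of Landau and Lifshitz. The density, the temperature and the encounter rate are arbitrary and stay fixed, and only the wavelength grows. We prove that the Green--Kubo formulas for the two viscosities and the heat conductivity converge to finite positive limits. On the diffusive scale, the shear, heat and sound modes converge to independent Ornstein--Uhlenbeck processes, whose rates are the classical combinations of these coefficients. The noise does not act on the positions, and no sector condition is available. Its place is taken by a Hardy inequality on the Poisson space.
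\end{abstract}

\section{Introduction}\label{sec:intro}

Flocks, swarms and schools are often described at large scales as fluids \cite{Vicsek,TonerTu}. For the Cucker--Smale model \cite{CS} the analogy is especially close. Ha and Ruggeri \cite{HR} identified the model with the balance laws of a homogeneous gas mixture, and in this way gave each agent a temperature. We ask whether such agents, once they move and fluctuate, really obey the dissipative equations of a fluid.

Ha, Hu, Ruggeri and Yang \cite{HHRY} recently added to this model a noise that conserves momentum and energy and is reversible for the Einstein distribution. They found the exact condition under which temperatures stay positive, proved exponential relaxation, and showed that the linearised system relaxes at the rates of classical mixture theory. Their construction is motivated by fluctuating thermodynamics, but it has no space variable, and spatial interactions are among the questions they leave open.

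In space, the slowest degrees of freedom are long waves of mass, momentum and energy. Landau and Lifshitz \cite{LL} postulated that their equilibrium fluctuations solve the linearised Navier--Stokes--Fourier equations with a random stress and a random heat flux. The transport coefficients should be given by the Green--Kubo formulas. Deriving this picture from a particle system is a basic problem of nonequilibrium statistical mechanics \cite[Part I, Chap.~7]{Spohn}. It is also the premise of energy-conserving dissipative particle dynamics \cite{BM,Espanol}. At a fixed density, even the convergence of the Green--Kubo formulas is in question, and it is expected to fail in dimensions one and two \cite{AW,LRY}.

The known results fall into three groups. For lattice gases in $d\ge3$, the fluctuation--dissipation theorem of Landim and Yau \cite{LY} leads to the incompressible Navier--Stokes equations \cite{EMY,QY} and to equilibrium fluctuations \cite{CLO,BEM}. These are the closest precedents. There the particles have finitely many velocities, and the noise moves the particles themselves. For particles that travel with their own velocities in the continuum, Olla, Varadhan and Yau \cite{OVY} treated the Euler scale, on which transport coefficients are invisible. Olla and Tremoulet \cite{OT} treated diffusive fluctuations when only mass is conserved. Finally, for hard spheres, the fluctuating Stokes--Fourier equations \cite{BGSS} and nonlinear fluid equations \cite{DHM} have been obtained through the Boltzmann equation. This requires the density to vanish, and the coefficients are those of kinetic theory.

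In this paper the agents move freely on a large torus. Each pair meets at a rate given by a Cucker--Smale weight, and at an encounter it undergoes a conservative exchange, for instance a run of the binary dynamics of \cite{HHRY}. Our first result is the convergence of the Green--Kubo formulas. Our second result is the Landau--Lifshitz limit for all $d+2$ hydrodynamic modes. Neither result involves a small parameter, a velocity cutoff or an ergodic hypothesis. To our knowledge, this is the first such derivation at fixed density for particles in the continuum that conserve mass, momentum and energy.

The obstacle is that the noise does not see the positions. Its Dirichlet form vanishes on all functions of the positions and degenerates in empty regions, so it does not control free transport. We use instead the fact that free transport preserves the order of the Poisson chaos expansion, and is a skew multiplier in Fourier variables on each chaos. The noise couples neighbouring orders, and one must exclude a loss of energy to infinite order. A Hardy inequality, proved with the long edges of the communication graph, bounds the coupling well enough to do so. The idea of cutting off in the degree of an expansion comes from \cite{LY,SVY}; see also \cite{KLO}. There the degree is preserved by the noise and changed by the drift, and here the roles are reversed. The last step is the perturbed test function method \cite{EK}.

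The scope of the results is as follows. The exchanges take place in discrete encounters, not continuously in time. The exponent of the weight lies in a window, which is $5<\beta<6$ for $d=3$. The limit equations are linear.

Section~\ref{sec:model} describes the model and Section~\ref{sec:main} states the results. Section~\ref{sec:hardy} proves the Hardy inequality. Section~\ref{sec:cell} solves the cell problem and constructs the transport coefficients, and Section~\ref{sec:fluct} treats the fluctuations. Open questions are collected in Section~\ref{sec:disc}, and the one-body estimates are proved in Appendix~\ref{app}.

\section{The model}\label{sec:model}

We choose units in which the mass of an agent, the Boltzmann constant, the equilibrium temperature and the number density equal one. Throughout, $d\ge3$.

\subsection{Binary exchanges}

An agent has a velocity $v\in\R^d$ and an internal energy $I=\alpha T>0$, where $\alpha>0$ is its heat capacity. We call $z=(v,I)$ its \emph{mark} and set
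\[
E(z)=\tfrac12|v|^2+I,\qquad \m(dz)=\text{const}\cdot I^\alpha e^{-E(z)}\,dv\,dI,\qquad \int d\m=1 .
\]
Let $\Pi$ be the conditional expectation on $L^2(\m\otimes\m)$ given the total momentum $v+v'$ and the total energy $E(z)+E(z')$. The conditional law has density proportional to $(TT')^\alpha$. It is the Einstein distribution of \cite{HHRY} for two identical constituents with $\varepsilon_1=\varepsilon_2=1/\alpha$.

An \emph{exchange rule} is a Markov kernel $q(z,z';dz_*dz_*')$. We write
\[
d\Q=\m(dz)\,\m(dz')\,q(z,z';dz_*dz'_*),\qquad \jump F=F(z_*,z'_*)-F(z,z').
\]

\noindent\textbf{Condition (E).}
\begin{enumerate}[label=(E\arabic*)]
\item Total momentum and total energy are conserved $\Q$-almost surely.
\item $\Q$ is invariant under the interchange of $(z,z')$ with $(z_*,z_*')$, under the interchange of the two agents, and under every orthogonal map applied to the four velocities.
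\item There is $c_q>0$ such that $\int|\jump F|^2d\Q\ge c_q\|F-\Pi F\|^2$ for all $F\in L^2(\m\otimes\m)$.
\end{enumerate}

The simplest example is complete relaxation, in which the new marks are drawn from the binary Einstein distribution. If $\alpha\ge1$, one may instead run the binary stochastic system of \cite{HHRY} for a fixed number $\tau>0$ of relaxation times. By a relaxation time we mean the inverse of the rate in \cite[Theorem~3.5(iii)]{HHRY}, which depends on the rest energy of the pair. Theorems 3.1, 3.3, 3.5 and 3.8 of \cite{HHRY} show that temperatures stay positive and that (E) holds with $c_q=2(1-e^{-\tau})$.

\subsection{The spatial model}

Let $\T_L=\R^d/L\Z^d$ with $L\ge4$. On $\T_L$, the difference $x-x'$ means its shortest representative. The communication weight is a measurable function $\psi$ on $[0,\infty)$.

\medskip
\noindent\textbf{Condition (W).} There are $C_0\ge1$ and $\beta\in(d+2,2d)$ such that
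\[
C_0^{-1}(1+r)^{-\beta}\le\psi(r)\le C_0(1+r)^{-\beta}.
\]
This includes the Cucker--Smale weight $\psi(r)=\psi_0(1+r^2)^{-\beta/2}$ for every $\psi_0>0$.

A configuration $\omega$ is a finite set of agents $p_a=(x_a,z_a)$. Between encounters, $\dot x_a=v_a$ and the marks are constant. Each unordered pair meets at rate $\psi_{ab}=\psi(|x_a-x_b|)$, and its marks then change according to $q$. The generator is
\[
\cL=A+S,\qquad A=\sum_av_a\cdot\partial_{x_a},\qquad Su=\sum_{a<b}\psi_{ab}\int\jump u_{ab}\,dq ,
\]
where $\jump u_{ab}$ is the change of $u$ in the encounter. For a fixed number of agents the rates are bounded, so the process $\omega_t$ is well defined. Its semigroup is denoted by $P_t$.

\medskip
\noindent$\bullet$ \textbf{Equilibrium.} Let $\mu$ be the Poisson law with intensity $dp=dx\,\m(dz)$. For each fixed number of agents, $A$ is skew-adjoint and $S$ is bounded and self-adjoint in $L^2(\mu)$. Hence $\mu$ is invariant, and the process is always started from $\mu$. Scalar products are linear in the first argument.

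\medskip
\noindent$\bullet$ \textbf{Hydrodynamic modes.} Let $\cI\subset L^2(\m)$ be the span of $1$, the components of $v$, and $E$. Put
\[
c_v=\alpha+1+\tfrac d2,\qquad c_p=c_v+1,\qquad c=\sqrt{c_p/c_v}.
\]
For a unit vector $\n$ and $\varphi\in\cI$, let $w_\varphi$ be the component of $(\n\cdot v)\varphi$ orthogonal to $\cI$. Complete $\n$ to an orthonormal basis by $\n_1,\dots,\n_{d-1}$. The shear, heat and sound modes are
\[
\varphi_{\perp,i}=\n_i\cdot v,\qquad \varphi_0=\frac{E-c_p}{\sqrt{c_p}},\qquad
\varphi_\pm=\frac1{\sqrt2}\Big(\frac E{\sqrt{c_vc_p}}\pm\n\cdot v\Big).
\]
We have $\int E\,d\m=c_v$, $\int E^2d\m=c_vc_p$ and $\int(\n\cdot v)^2E\,d\m=c_p$. It follows that the modes $\varphi_\sigma$ form an orthonormal basis of $\cI$, and that
\begin{equation}\label{eq:euler}
(\n\cdot v)\varphi_\sigma=c_\sigma\varphi_\sigma+w_{\varphi_\sigma},\qquad c_{\perp,i}=c_0=0,\quad c_\pm=\pm c .
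\end{equation}
For $\ell\in\Z^d\setminus\{0\}$ we put $k=2\pi\ell/L$ and $\n=\ell/|\ell|$, and define
\[
B_k(\varphi)=L^{-d/2}\sum_ae^{ik\cdot x_a}\varphi(z_a),\qquad
Y^L_{\ell,\sigma}(t)=e^{-ic_\sigma|k|L^2t}\,B_k(\varphi_\sigma)(\omega_{L^2t}).
\]
Thus $Y^L_{\ell,\sigma}$ is the mode on the diffusive time scale, with the acoustic oscillation removed.

\medskip
\noindent$\bullet$ \textbf{Currents.} The total current of $\varphi\in\cI$ in the direction $\n$, with its Euler part subtracted, is
\[
J_t=\int_0^t\sum_aw_\varphi(z_a(s))\,ds+\sum_{\text{encounters in }[0,t]}\n\cdot(x_a-x_b)\,\big(\varphi(z_{a*})-\varphi(z_a)\big).
\]
By (E1), each term of the last sum is symmetric in the two agents $a,b$.

\section{Main results}\label{sec:main}

Conditions (E) and (W) are assumed from now on. The first theorem constructs the transport coefficients.

\begin{theorem}\label{thm:GK}
There are constants $\nu_\perp,\nu_\parallel,\kappa\in(0,\infty)$ with the following property. Let $\n$ be a unit vector and let $\varphi=r+\mathbf a\cdot v+sE$ be real. If $\lambda\to0$ and $L\to\infty$ with $\lambda L^2\ge1$, then
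\[
\frac{\lambda^2}{2L^d}\int_0^\infty e^{-\lambda t}\,\EE J_t^2\,dt\ \longrightarrow\
\nu_\perp|\mathbf a-(\mathbf a\cdot\n)\n|^2+\nu_\parallel(\mathbf a\cdot\n)^2+\kappa s^2 .
\]
\end{theorem}
\begin{proof} See Section~\ref{sec:proofGK}. \end{proof}

The left-hand side is an Abel mean of $\EE J_t^2/(2tL^d)$, which is the Green--Kubo formula in Einstein--Helfand form. The three constants are the shear viscosity, the longitudinal viscosity and the heat conductivity. We set
\begin{equation}\label{eq:rates}
D_{\perp,i}=\nu_\perp,\qquad D_0=\frac\kappa{c_p},\qquad D_\pm=\frac12\Big(\nu_\parallel+\frac{\kappa}{c_vc_p}\Big),
\qquad \gamma_{\ell,\sigma}=4\pi^2|\ell|^2D_\sigma .
\end{equation}
The second theorem shows that these coefficients govern the long waves.

\begin{theorem}\label{thm:LL}
The following assertions hold as $L\to\infty$.
\begin{enumerate}
\item For all $\ell\ne0$ and $\sigma$, locally uniformly in $t\ge0$,
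\[
\EE\Big|\,\EE\big[Y^L_{\ell,\sigma}(t)\,\big|\,\omega_0\big]-e^{-\gamma_{\ell,\sigma}t}\,Y^L_{\ell,\sigma}(0)\Big|^2\longrightarrow0 .
\]
\item Let $\mathbb K\subset\Z^d\setminus\{0\}$ be a finite set containing no pair $\pm\ell$. The processes $Y^L_{\ell,\sigma}$, for $\ell\in\mathbb K$ and all $\sigma$, converge jointly in finite-dimensional distributions to the independent stationary solutions of
\[
dY_{\ell,\sigma}=-\gamma_{\ell,\sigma}Y_{\ell,\sigma}\,dt+\sqrt{2\gamma_{\ell,\sigma}}\,dW_{\ell,\sigma}.
\]
Here the $W_{\ell,\sigma}$ are independent complex Brownian motions with $\EE|W_{\ell,\sigma}(t)|^2=t$.
\end{enumerate}
\end{theorem}
\begin{proof} See Section~\ref{sec:proofLL}. \end{proof}

\begin{remark}
We comment on the meaning of these results.
\begin{enumerate}
\item The Landau--Lifshitz equations for the density, velocity and temperature fluctuations $(\varrho,U,\Theta)$ of this gas are
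\begin{gather*}
\partial_t\varrho+\dv U=0,\qquad c_v\partial_t\Theta+\dv U=\kappa\Delta\Theta+\text{noise},\\
\partial_tU+\grad(\varrho+\Theta)=\nu_\perp\Delta U+(\nu_\parallel-\nu_\perp)\grad\dv U+\text{noise}.
\end{gather*}
Their normal modes have exponents $ic_\sigma|k|-D_\sigma|k|^2+O(|k|^3)$, with $D_\sigma$ as in \eqref{eq:rates}. The noise is fixed by the static variances. So Theorem~\ref{thm:LL}(ii) is precisely their diffusive limit. The modes with $-\ell$ are complex conjugates of modes with $\ell$.
\item Assertion (i) is Onsager's regression hypothesis. By the Cauchy--Schwarz inequality, it also gives the relaxation of the mean fields for initial laws whose densities are bounded in $L^2(\mu)$.
\item The inequality $\beta>d+2$ says that $\psi$ has a finite second moment. Without it, the mean square transfer per unit time in the encounters is infinite in infinite volume. The inequality $\beta<2d$ is used only in Section~\ref{sec:hardy}.
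\end{enumerate}
\end{remark}

\section{A Hardy inequality on the Poisson space}\label{sec:hardy}

In this section we split the gradient of the noise into a one-body and a two-body part, and bound the two-body part by the full gradient. Constants $C,c'$ do not depend on $L$.

\subsection{The chaos expansion}

We use the following facts from \cite[Chaps.~4 and 18]{LP}. The Mecke formula reads
\[
\EE\sum_aF(p_a,\omega-p_a)=\int\EE F(p,\omega)\,dp ,
\]
and it has an analogue for pairs. Let $D_pu(\omega)=u(\omega+p)-u(\omega)$. The \emph{kernels} of $u\in L^2(\mu)$ are the symmetric functions $u_n=\EE D_{p_1}\cdots D_{p_n}u$. The map $u\mapsto(u_n)_{n\ge0}$ is unitary for the norm
\[
\|u\|^2=\sum_n\|u_n\|^2,\qquad \|u_n\|^2:=\frac1{n!}\int|u_n|^2\,dp_1\cdots dp_n .
\]
We identify a function with its kernels. The number operator $\cN$ multiplies $u_n$ by $n$. The kernels of $D_pu$ are $u_{n+1}(p,\cdot)$, so that for $s\ge0$
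\begin{equation}\label{eq:number}
\int\|D_pu\|^2dp=\|\cN^{1/2}u\|^2,\qquad \int\|(1+\cN)^{s}D_pu\|^2dp\le\|(1+\cN)^{s+1/2}u\|^2 .
\end{equation}
Free flight moves each agent separately and preserves $dp$. Hence $A$ acts on $u_n$ as $\sum_{j\le n}v_j\cdot\partial_{x_j}$.

An \emph{encounter} is a point $e=(x,x',z,z',z_*,z_*')$. We write $p=(x,z)$, $p'=(x',z')$, $p_*=(x,z_*)$ and $p'_*=(x',z_*')$, and set
\[
M(de)=\tfrac14\psi(|x-x'|)\,dx\,dx'\,d\Q,\qquad
\nabla u(e,\omega)=u(\omega+p_*+p'_*)-u(\omega+p+p').
\]
A \emph{form} is an element $G$ of $L^2(M\otimes\mu)$, and $G_n$ denotes its kernels in the variable $\omega$. Let $u$ be in the domain of $\cL$, and let $F$ be in the domain of $A$ with $\nabla F\in L^2$. The Mecke formula and (E2), applied for each fixed number of agents, give
\begin{equation}\label{eq:weak}
-\la\cL u,F\ra=\la\nabla u,\nabla F\ra+\la u,AF\ra,\qquad -\re\la\cL u,u\ra=\|\nabla u\|^2 .
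\end{equation}

Since $u(\omega+p+p')=u+D_pu+D_{p'}u+D_pD_{p'}u$, we have $\nabla=\nabla_1+\nabla_2$, where
\[
\nabla_1u=\jump{D_pu+D_{p'}u},\qquad\nabla_2u=\jump{D_pD_{p'}u}.
\]
These operators lower the order by one and by two:
\begin{equation}\label{eq:split}
(\nabla u)_n=\nabla_1u_{n+1}+\nabla_2u_{n+2},\qquad
\|\nabla_1u_n\|\le C\sqrt n\,\|u_n\|,\qquad\|\nabla_2u_n\|\le Cn\|u_n\| .
\end{equation}
Let $\Pz$ denote integration of all the marks of a kernel against $\m$. Let $\delta_j$ be the identity minus integration of the $j$-th mark. Both $\nabla_1$ and $\nabla_2$ vanish on the range of $\Pz$. By the Efron--Stein inequality and symmetry,
\begin{equation}\label{eq:ES}
\|\nabla_2u\|^2\le C\iint\psi(|x-x'|)\,\EE|\delta_zD_pD_{p'}u|^2\,dp\,dp',
\end{equation}
where $\delta_z$ acts on the mark of $p$.

The next lemma is proved in Appendix~\ref{app}. We write $\vartheta(k)=\min(|k|^2,1)$, and normalise Fourier transforms so that Parseval's identity holds.

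\begin{lemma}\label{lem:one}
\begin{enumerate}
\item If $\hat u_n$ is the Fourier transform in $x_1$, then $\sum_{k_1}\vartheta(k_1)\|\delta_1\hat u_n(k_1)\|^2\le C_n\|\nabla_1u_n\|^2$.
\item If $u_1=L^{-d/2}e^{ik\cdot x}g(z)$ with $g\perp\cI$ and $|k|$ small enough, then $\|g\|\le C\|\nabla_1u_1\|$.
\item For a Hilbert-space valued function $g$ on $\T_L$ and a weight $\chi\ge0$,
\[
\int\chi|g|^2dx\le C\big(\|\chi\|_1+\|\chi\|_\infty\big)\sum_k\big(\vartheta(k)+L^{-2}\big)|\hat g(k)|^2 .
\]
On $\R^d$ the same holds with $\int\vartheta|\hat g|^2dk$ in place of the sum, whenever $\hat g$ is a function.
\end{enumerate}
\end{lemma}

\subsection{Voids and clusters}

The graph of the agents conducts badly near a void, and carries too much mass near a cluster. We measure both defects by one random variable. Fix $y\in\T_L$, and let $j_L$ be the largest integer with $2^{j_L}\le L/2$. For $1\le j\le j_L$, let $V_j$ be the volume of the annulus $\mathsf A_j=\{2^{j-1}\le|x-y|<2^j\}$ and let $N_j$ be the number of agents in it. Put
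\[
N_\psi=\sum_a\psi(|x_a-y|),\qquad X_y=1+N_\psi+\sum_jV_j\mathbf 1_{\{N_j<V_j/8\}},\qquad \theta=\frac\beta d-1\in(0,1).
\]
The variable $X_y$ depends only on the positions, and
\begin{equation}\label{eq:add}
X_y(\omega+p)\le CX_y(\omega).
\end{equation}

\begin{lemma}\label{lem:X}
For every $F$ we have $\EE[X_y^\theta|F|^2]\le C\|(1+\cN)^{\theta/2}F\|^2$, uniformly in $y$.
\end{lemma}
\begin{proof}
By the Mecke formula and \eqref{eq:number},
\[
\EE[N_\psi|F|^2]=\int\psi(|x-y|)\,\EE|F+D_pF|^2dp\le C\|(1+\cN)^{1/2}F\|^2 .
\]
Let $\chi$ be equal to $1$ on $[0,\frac18]$, equal to $0$ on $[\frac14,\infty)$, and affine in between. Put $\tilde F=\chi(N_j/V_j)F$. Integrating $|\tilde F(\omega)|^2\le2|\tilde F(\omega+p)|^2+2|D_p\tilde F|^2$ over $x\in\mathsf A_j$ gives
\[
V_j\|\tilde F\|^2\le2\,\EE[N_j|\tilde F|^2]+2\int_{\mathsf A_j}\|D_p\tilde F\|^2dp .
\]
The first term on the right is at most $\frac12V_j\|\tilde F\|^2$. Moreover $|D_p\tilde F|\le|D_pF|+8|F|/V_j$. Therefore
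\[
V_j\,\EE[\mathbf 1_{\{N_j<V_j/8\}}|F|^2]\le C\int_{\mathsf A_j}\|D_pF\|^2dp+CV_j^{-1}\|F\|^2 .
\]
The annuli are disjoint and $\sum_jV_j^{-1}\le C$. Summing over $j$ shows that $X_y\le C(1+\cN)$ as quadratic forms. By the L\"owner--Heinz inequality, this order is preserved by the power $\theta\in(0,1)$.
\end{proof}

\begin{lemma}\label{lem:chain}
For every configuration and all real numbers $f_a$,
\[
\sum_a\psi(|x_a-y|)f_a^2\le CX_y^\theta\Big(\cD(f)+L^{d-\beta}\sum_af_a^2\Big),\qquad
\cD(f):=\sum_{a<b}\psi_{ab}(f_a-f_b)^2 .
\]
\end{lemma}
\begin{proof}
Write $X=X_y$ and note that $d\theta=\beta-d$. If $X\ge V_{j_L}$, then $X^\theta L^{d-\beta}\ge c'$, and the claim follows because $\psi$ is bounded.

Otherwise, let $j$ be the least index with $V_j>X$. Then $V_j\le CX$. By the definition of $X$, we have $N_i\ge V_i/8$ for all $i\ge j$. Let $\bar f_i$ be the average of $f$ over the agents in $\mathsf A_i$. Two agents in consecutive annuli have $\psi_{ab}\ge c'2^{-i\beta}$. So Jensen's inequality gives, for $j\le i<j_L$,
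\[
|\bar f_i-\bar f_{i+1}|^2\le C2^{i(\beta-2d)}\cD(f),\qquad \bar f_{j_L}^{\,2}\le CL^{-d}\sum_af_a^2 .
\]
Since $\beta<2d$, the increments are summable, and $\bar f_j^{\,2}\le CV_j^{\theta-1}\cD(f)+CL^{-d}\sum_af_a^2$. Using $N_\psi\le X<V_j\le L^d$, we obtain
\[
N_\psi\bar f_j^{\,2}\le CX^\theta\cD(f)+C(X/L^d)^\theta\sum_af_a^2 .
\]
Finally, if $x_b\in\mathsf A_j$, then $\psi(|x_a-y|)\le C2^{j\beta}\psi_{ab}$ by (W). Hence
\[
\sum_a\psi(|x_a-y|)(f_a-\bar f_j)^2\le\frac{C2^{j\beta}}{N_j}\,\cD(f)\le CV_j^\theta\cD(f)\le CX^\theta\cD(f).
\]
The last two estimates prove the lemma.
\end{proof}

\subsection{The inequality}

\begin{proposition}\label{prop:hardy}
There are constants $K$ and $C$ such that, for all $R\ge K$ and all $u\in L^2(\mu)$ with $\nabla u\in L^2$,
\[
\sum_{n\ge2}\frac{\|\nabla_2u_n\|^2}{n^2(1+n/R)^2}\le C\|\nabla u\|^2+CR\,L^{d-\beta}\|u\|^2 .
\]
\end{proposition}
\begin{proof}
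$\diamond$ Step A (an unweighted bound). We first show that, for $u$ in the domain of $\cN^2$,
\begin{equation}\label{eq:hardy0}
\|\nabla_2u\|^2\le C\|(1+\cN)^{(1+\theta)/2}\nabla u\|^2+CL^{d-\beta}\|(1+\cN)^{1+\theta/2}u\|^2 .
\end{equation}
For $p'=(y,z')$ put $F=D_{p'}u$. Let $\|\cdot\|_\omega$ be the $L^2$ norm over the marks at fixed positions, and let $f_a=\|\delta_aF\|_\omega$, where $\delta_a$ acts on the mark of agent $a$. By \eqref{eq:ES} and the Mecke formula,
\[
\|\nabla_2u\|^2\le C\int dp'\ \EE\sum_a\psi(|x_a-y|)f_a^2 .
\]
Let $F^{ab}$ be $F$ with the marks of $a$ and $b$ interchanged. Then $f_b=\|\delta_aF^{ab}\|_\omega$. The function $\Pi_{ab}F$ is invariant under this interchange, so
\[
|f_a-f_b|\le\|F-F^{ab}\|_\omega\le2\|F-\Pi_{ab}F\|_\omega .
\]
Now (E3), the Mecke formula, \eqref{eq:add} and Lemma~\ref{lem:X} give
\begin{align*}
\EE[X_y^\theta\cD(f)]&\le C\int\EE[X_y^\theta|\nabla F|^2]\,dM\le C\|(1+\cN)^{\theta/2}\nabla F\|^2,\\
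\EE\Big[X_y^\theta\sum_af_a^2\Big]&\le C\int\EE[X_y^\theta|D_pF|^2]\,dp\le C\|(1+\cN)^{(1+\theta)/2}F\|^2 .
\end{align*}
We apply Lemma~\ref{lem:chain}, note that $\nabla F=D_{p'}\nabla u$, and integrate in $p'$ using \eqref{eq:number}. This proves \eqref{eq:hardy0}.

\smallskip
$\diamond$ Step B (weights). Let $W_n=(K+n)^{-1}(1+n/R)^{-1}$, and let $\tilde u$ have kernels $W_nu_n$. Then $\tilde u$ is in the domain of $\cN^2$. By \eqref{eq:split},
\[
(\nabla\tilde u)_n=W_{n+1}(\nabla u)_n+(W_{n+2}-W_{n+1})\nabla_2u_{n+2}.
\]
For $R\ge K\ge1$ we have
\[
|W_{n+2}-W_{n+1}|\le\frac{3W_{n+2}}{K+n},\qquad(1+n)^{1+\theta}W_{n+1}^2\le1,\qquad(1+n)^{2+\theta}W_n^2\le CR .
\]
So \eqref{eq:hardy0}, applied to $\tilde u$, yields
\[
\sum_nW_n^2\|\nabla_2u_n\|^2\le C\|\nabla u\|^2+CK^{\theta-1}\sum_nW_n^2\|\nabla_2u_n\|^2+CRL^{d-\beta}\|u\|^2 ,
\]
with $C$ independent of $K$. The sum is finite by \eqref{eq:split}. Since $\theta<1$, we can fix $K$ so large that the middle term is absorbed.
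\end{proof}

Taking $R=K$ and using \eqref{eq:split} and $\beta>d+2$, we obtain for each fixed $n$
\begin{equation}\label{eq:fixedn}
\|\nabla_1u_n\|+\|\nabla_2u_n\|\le C_n\big(\|\nabla u\|+L^{-1}\|u\|\big).
\end{equation}

\section{The transport coefficients}\label{sec:cell}

We now formulate a cell problem in infinite volume. We show that the resolvent equations on the torus converge to it, and that it has a unique solution.

\subsection{The cell problem}

A kernel of order $n\ge1$ with positions in $\R^d$ is \emph{stationary} if it is invariant under common translations. Let $\cH_n$ be the space of symmetric stationary kernels with finite norm, where the norm is computed with one position fixed. Define in the same way the space $\cF_n$ of stationary kernels of forms, $n\ge0$, and let $\cF=\bigoplus_n\cF_n$. The operators $\nabla_1:\cH_n\to\cF_{n-1}$ and $\nabla_2:\cH_n\to\cF_{n-2}$ are given by the same formulas as before, and are bounded. The Fourier transform of a stationary kernel lives on $\{k_1+\dots+k_n=0\}$.

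A stationary kernel is \emph{local} if the mutual distances of its positions are bounded on its support. A \emph{test kernel} is a local symmetric kernel that is smooth in the positions, with all derivatives of at most polynomial growth in the marks. A finite sequence $f=(f_n)_{n\ge1}$ of test kernels is \emph{admissible} if
\[
f_1\perp\cI,\qquad \Pz Af_n=0\quad\text{for all }n .
\]
Let $\cE_1=\cI^\perp\subset L^2(\m)=\cH_1$. For $n\ge2$, let $\cE_n$ consist of the symmetric stationary kernels $u_n$ that are locally square integrable and tempered, whose Fourier transform is a function, and that satisfy
\begin{equation}\label{eq:En}
\Pz u_n=0,\qquad\nabla_1u_n\in\cF_{n-1},\qquad\int\vartheta(k_j)\|\delta_j\hat u_n\|^2dk<\infty\quad(1\le j\le n).
\end{equation}
By \eqref{eq:ES} and Lemma~\ref{lem:one}(iii), such kernels obey
\begin{equation}\label{eq:nabla2}
\|\nabla_2u_n\|^2\le C_n\int\vartheta(k_1)\|\delta_1\hat u_n\|^2dk .
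\end{equation}
Fix a unit vector $\n$. For $\varphi\in\cI$ put
\[
b_\varphi(e)=\n\cdot(x-x')\,\big(\varphi(z_*)-\varphi(z)\big).
\]
This form belongs to $\cF_0$ because $\beta>d+2$.

\begin{definition}\label{def:cell}
A sequence $u=(u_n)_{n\ge1}$ with $u_n\in\cE_n$ solves the \emph{cell problem} for $\varphi$ if
\begin{equation}\label{eq:class}
\eta:=b_\varphi+\nabla u\in\cF,\qquad\sum_nn^{-2}\|\nabla_2u_n\|^2<\infty,
\end{equation}
and, for every admissible $f$,
\begin{equation}\label{eq:cell}
\la\eta,\nabla f\ra+\la u,Af\ra=\la w_\varphi,f_1\ra .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:energy}
Every solution satisfies $\re\la\eta,\nabla u\ra=\re\la w_\varphi,u_1\ra$. For each $\varphi$ there is at most one solution.
\end{proposition}
\begin{proof}
Put $T_n=\re\big(\la\eta_{n-1},\nabla_1u_n\ra+\la\eta_{n-2},\nabla_2u_n\ra\big)$, with $\eta_{-1}=0$.

\smallskip
$\diamond$ Step A (order one). Stationary kernels of order one are annihilated by $A$. So \eqref{eq:cell} gives $\la\eta_0,\nabla_1f_1\ra=\la w_\varphi,f_1\ra$ for a dense set of $f_1\in\cI^\perp$. Hence $T_1=\re\la w_\varphi,u_1\ra$.

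\smallskip
$\diamond$ Step B (a fixed order $n\ge2$). We show that $T_n=0$. Put
\[
G=\nabla_1^*\eta_{n-1}+\nabla_2^*\eta_{n-2}\in\cH_n .
\]
Then $\Pz G=0$, and $\la G,f\ra+\la u_n,Af\ra=0$ for admissible $f$ of order $n$.

In Fourier variables, $A$ is multiplication by $i\Omega$, where $\Omega=\sum_jk_j\cdot v_j$. The squared norm of $\Omega$ in $L^2(\m^{\otimes n})$ is $|k|^2=\sum_j|k_j|^2$. For any test kernel $g$, the kernel
\[
f=\sum_j\Delta_{x_j}g-A\,\Pz Ag
\]
is admissible, because $\Pz A^2=\sum_j\Delta_{x_j}$ on kernels without marks. Its Fourier transform is $-|k|^2$ times the component of $\hat g$ orthogonal to $\Omega$.

Take for $g$ symmetrised products of a smooth local function of the positions and a bounded, compactly supported function of the marks. Since $\hat G$ and $\hat u_n$ are functions, we conclude that for almost every $k$ there is a scalar $\zeta(k)$ with
\begin{equation}\label{eq:fibre}
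\hat G(k)-i\Omega\,\hat u_n(k)=\zeta(k)\,\Omega .
\end{equation}
In particular $\Omega\hat u_n(k)\in L^2(\m^{\otimes n})$. Integrating \eqref{eq:fibre} over the marks shows that $\hat u_n(k)\perp\Omega$. Pairing \eqref{eq:fibre} with $\hat u_n(k)$, we find
\[
\re\la\hat G(k),\hat u_n(k)\ra=0\qquad\text{for almost every }k .
\]
Let $u^\varepsilon$ have Fourier transform $\hat u_n\mathbf 1_{\{\min_j|k_j|\ge\varepsilon\}}$. Since $\Pz u_n=0$, we have $\|\hat u_n\|^2\le\sum_j\|\delta_j\hat u_n\|^2$, so $u^\varepsilon\in\cH_n$ by \eqref{eq:En}. Thus $\re\la G,u^\varepsilon\ra=0$.

For fixed $x-x'$, the operator $\nabla_1$ consists of translations and operations on the marks. It therefore commutes with the cutoff, and $\nabla_1u^\varepsilon\to\nabla_1u_n$ by dominated convergence. By \eqref{eq:nabla2}, also $\nabla_2u^\varepsilon\to\nabla_2u_n$. Hence $T_n=0$.

\smallskip
$\diamond$ Step C (summation over the orders). Let $\chi_n=(1-(n-1)/N)_+$. By Steps A and B and \eqref{eq:split},
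\[
\re\la w_\varphi,u_1\ra=\sum_{n\ge1}\chi_nT_n
=\sum_{n\ge0}\chi_{n+1}\re\la\eta_n,(\nabla u)_n\ra-\frac1N\sum_{0\le n<N}\re\la\eta_n,\nabla_2u_{n+2}\ra .
\]
The modulus of the last term is at most
\[
\sum_{0\le n<N}\frac{n+2}N\,\|\eta_n\|\,\frac{\|\nabla_2u_{n+2}\|}{n+2}.
\]
By \eqref{eq:class} and dominated convergence, this tends to zero as $N\to\infty$. The identity follows.

\smallskip
$\diamond$ Step D (uniqueness). The difference $u$ of two solutions solves the problem for $\varphi=0$. The identity gives $\eta=\nabla u=0$. Then $G=0$ in \eqref{eq:fibre}, so $\hat u_n$ does not depend on the marks. Hence $u_n=0$ for $n\ge2$. It follows that $\nabla_1u_1=(\nabla u)_0=0$. By (E3), $u_1(z)+u_1(z')$ is then a function of the conserved totals. So $u_1\in\cI$, as shown in Appendix~\ref{app}, and $u_1=0$.
\end{proof}

\subsection{Passage from the torus}

Let $L\to\infty$ along a sequence, and let $k=k_L\in(2\pi/L)\Z^d$ tend to zero; $k=0$ is allowed. A function or form on $\T_L$ has \emph{wave number} $k$ if a translation of all positions by $y$ multiplies it by $e^{ik\cdot y}$.

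For a local stationary kernel $f$ of order $n$ and large $L$, define its copy on the torus by
\[
\iota f=L^{-d/2}e^{ik\cdot\bar x}f,\qquad\bar x=\frac1n\sum_jx_j .
\]
Here the cluster of positions is lifted to $\R^d$. For kernels of forms we use the phase $e^{ik\cdot x}$. Then $\|\iota f\|=\|f\|$. For a test kernel, with $\bar v=\frac1n\sum_jv_j$,
\begin{equation}\label{eq:Aiota}
A\,\iota f=\iota(Af)+i\,\iota\big((k\cdot\bar v)f\big).
\end{equation}

For kernels $u^L$ of wave number $k$, we write $u^L\wto u$ if $\la u^L,\iota f\ra\to\la u,f\ra$ for every local square integrable $f$. This is weak convergence of $L^{d/2}u^L$ in $L^2_{\rm loc}$, since the phases tend to one on bounded sets. Bounded sequences have weakly convergent subsequences, and norms are lower semicontinuous. Forms $G^L$ converge \emph{strongly} to $G\in\cF$ if $G^L_n\wto G_n$ for all $n$ and $\|G^L\|\to\|G\|$. In that case
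\begin{equation}\label{eq:strong}
\|G^L-\iota G'\|\to\|G-G'\|\qquad\text{for every local $G'$ of finite order.}
\end{equation}
Local forms of finite order are dense in $\cF$. So the scalar product of a bounded, weakly convergent sequence with a strongly convergent one passes to the limit.

For every test kernel, $\nabla\iota f\to\nabla f$ strongly. Indeed, on $\{|x-x'|\le r\}$ it is the copy of a local form up to an error $O(|k|)$, and the rest has squared norm at most $C\int_{|y|>r}\psi(|y|)\,dy$.

\begin{lemma}\label{lem:compact}
Let $u^L\in L^2(\mu)$ have wave number $k$. Suppose that $u^L_0=0$, that $u^L_1=\iota g^L$ with $g^L\perp\cI$, and that
\[
\|\nabla u^L\|+L^{-1}\|u^L\|\le C .
\]
Then there are $u_n\in\cE_n$ such that, along a subsequence,
\[
(1-\Pz)u^L_n\wto u_n\ \text{ for all $n$},\qquad\nabla u^L\wto\nabla u\in\cF,\qquad\sum_nn^{-2}\|\nabla_2u_n\|^2<\infty .
\]
\end{lemma}
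\begin{proof}
By \eqref{eq:fixedn}, the forms $\nabla_1u_n^L$ and $\nabla_2u^L_n$ are bounded for each $n$. Lemma~\ref{lem:one}(ii) then bounds $g^L$. For $n\ge2$, Lemma~\ref{lem:one}(i) gives
\begin{equation}\label{eq:wtd}
\sum_{k_1}\big(\vartheta(k_1)+L^{-2}\big)\|\delta_1\hat u^L_n(k_1)\|^2\le C_n .
\end{equation}
Apply Lemma~\ref{lem:one}(iii) in the variable $x_1$, with $\chi$ the indicator of a ball around $x_2$. This shows that $L^{d/2}\delta_1u_n^L$ is locally bounded in $L^2$. By symmetry the same holds for each $\delta_j$, and hence for $L^{d/2}(1-\Pz)u_n^L$. We extract weak limits $u_n$ by a diagonal argument.

The operators $\nabla_1,\nabla_2$ ignore $\Pz u_n^L$ and are continuous on $L^2_{\rm loc}$, so they pass to the limit. Lower semicontinuity gives $\nabla_1u_n\in\cF_{n-1}$ and $\nabla u\in\cF$. In Proposition~\ref{prop:hardy} we have $L^{d-\beta}\|u^L\|^2\le CL^{d+2-\beta}\to0$. Letting first $L\to\infty$ and then $R\to\infty$ gives the bound on the sum.

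It remains to identify the Fourier transform. Let $f$ be local and smooth in the positions, not necessarily symmetric. By \eqref{eq:wtd} and the Cauchy--Schwarz inequality,
\[
|\la\delta_1u_n^L,\iota f\ra|^2\le C_nL^{-d(n-1)}\sum_{k_1+\dots+k_n=k}\frac{\|\hat f(k_1-k/n,\dots,k_n-k/n)\|^2}{\vartheta(k_1)+L^{-2}} .
\]
The function $\hat f$ is of Schwartz class, and
\[
L^{-d}\sum_{|k_1|\le\varepsilon}\big(\vartheta(k_1)+L^{-2}\big)^{-1}\le C(\varepsilon^{d-2}+L^{2-d}).
\]
So the Riemann sums converge, and $|\la\delta_1u_n,f\ra|^2\le C_n\int\vartheta(k_1)^{-1}\|\hat f\|^2dk$. By the Riesz representation theorem, $\delta_1\hat u_n$ is a function in $L^2(\vartheta(k_1)dk)$. The same holds for each $\delta_j$. Since $\Pz u_n=0$, the kernel $u_n$ is a sum of partial mark averages of the $\delta_ju_n$. Hence $u_n\in\cE_n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:GK}}\label{sec:proofGK}

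Here $k=0$ and $\varphi$ is real. Let $b^L$ be $L^{-d/2}b_\varphi$, regarded as a form on the torus. By dominated convergence, $b^L\to b_\varphi$ strongly.

\smallskip
$\diamond$ Step A (resolvent formula). The drift of $L^{-d/2}J_t$ is
\[
j=\iota w_\varphi+\sum_{a<b}\psi_{ab}\int b^L\,dq .
\]
Since $b^L$ changes sign when an encounter is reversed, $\la j,F\ra=\la\iota w_\varphi,F\ra-\la b^L,\nabla F\ra$. Let $u^L=(\lambda-\cL)^{-1}j$ and $\eta^L=b^L+\nabla u^L$. By \eqref{eq:weak},
\begin{align}
\lambda\la u^L,F\ra+\la\eta^L,\nabla F\ra+\la u^L,AF\ra&=\la\iota w_\varphi,F\ra,\label{eq:res0}\\
\lambda\|u^L\|^2+\la\eta^L,\nabla u^L\ra&=\la\iota w_\varphi,u^L\ra.\label{eq:en0}
\end{align}
The process
\[
\mathcal M_t=L^{-d/2}J_t+u^L(\omega_t)-u^L(\omega_0)-\lambda\int_0^tu^L(\omega_s)\,ds
\]
is a compensated sum of jumps $\eta^L$. So it is a martingale with $\EE\mathcal M_t^2=2t\|\eta^L\|^2$. Integration by parts gives
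\[
Z:=L^{-d/2}\int_0^\infty e^{-\lambda t}dJ_t=u^L(\omega_0)+\int_0^\infty e^{-\lambda t}d\mathcal M_t .
\]
Since $J$ has stationary increments, $2\EE J_sJ_t=\EE J_s^2+\EE J_t^2-\EE J_{|t-s|}^2$. Inserting this in $Z=\lambda L^{-d/2}\int e^{-\lambda t}J_t\,dt$ and using \eqref{eq:en0}, we obtain
\begin{equation}\label{eq:GKformula}
\frac{\lambda^2}{2L^d}\int_0^\infty e^{-\lambda t}\EE J_t^2\,dt=\lambda\EE Z^2=\lambda\|u^L\|^2+\|\eta^L\|^2=\la\eta^L,b^L\ra+\la u^L,\iota w_\varphi\ra .
\end{equation}

$\diamond$ Step B (the limit). The function $u^L$ is translation invariant. Testing \eqref{eq:res0} with constants and with the conserved totals shows that $u_0^L=0$ and that $u_1^L=\iota g^L$ with $g^L\perp\cI$. By \eqref{eq:en0}, Lemma~\ref{lem:one}(ii) and \eqref{eq:fixedn},
\[
\lambda\|u^L\|^2+\|\nabla u^L\|^2\le C\big(\|\nabla u^L\|+L^{-1}\|u^L\|\big).
\]
Since $\lambda\ge L^{-2}$, the left-hand side is bounded, and Lemma~\ref{lem:compact} applies.

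Take $F=\iota f$ in \eqref{eq:res0}, with $f$ admissible. The first term is $O(\sqrt\lambda)$. The third term involves only $(1-\Pz)u^L_n$, because $\Pz Af_n=0$. So every limit point solves the cell problem.

By Proposition~\ref{prop:energy} and linearity, the cell problem has exactly one solution $u^\varphi$ for every complex $\varphi\in\cI$. It is real when $\varphi$ is real. Put $\eta^\varphi=b_\varphi+\nabla u^\varphi$ and
\begin{equation}\label{eq:D}
\DD_\n(\varphi,\varphi')=\la\eta^\varphi,b_{\varphi'}\ra+\la u_1^\varphi,w_{\varphi'}\ra .
\end{equation}
Then \eqref{eq:GKformula} converges to $\DD_\n(\varphi,\varphi)$. By the energy identity,
\begin{equation}\label{eq:Deta}
\DD_\n(\varphi,\varphi)=\|\eta^\varphi\|^2\qquad\text{for real }\varphi .
\end{equation}

$\diamond$ Step C (structure and positivity). By (E2) and uniqueness, $\DD$ is invariant when an orthogonal map is applied to $\n$ and to the velocities. Also $\DD_{-\n}=\DD_\n$, since $b$, $w$ and $u$ all change sign with $\n$. So $\DD_\n$ is invariant under all orthogonal maps that preserve the line $\R\n$. Moreover $b_1=0$ and $w_1=0$. For real $\varphi=r+\mathbf a\cdot v+sE$ and $\varphi'=r'+\mathbf a'\cdot v+s'E$, these facts force
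\begin{equation}\label{eq:Dform}
\DD_\n(\varphi,\varphi')=\nu_\perp\,\mathbf a_\perp\cdot\mathbf a'_\perp+\nu_\parallel(\mathbf a\cdot\n)(\mathbf a'\cdot\n)+\kappa ss',
\end{equation}
where $\mathbf a_\perp=\mathbf a-(\mathbf a\cdot\n)\n$. The three constants do not depend on $\n$.

Testing \eqref{eq:cell} with $f=w_\varphi$ gives $\|w_\varphi\|^2\le\|\eta^\varphi\|\,\|\nabla_1w_\varphi\|$. For $\varphi=\n_1\cdot v$, $\n\cdot v$ and $E$,\[
w_\varphi=(\n\cdot v)(\n_1\cdot v),\qquad(\n\cdot v)^2-E/c_v,\qquad(\n\cdot v)(E-c_p),
\]
respectively. None of these vanishes, so the three constants are positive by \eqref{eq:Deta}. This completes the proof. \qed

\section{Equilibrium fluctuations}\label{sec:fluct}

In this section we prove Theorem~\ref{thm:LL}. We first correct each mode to an approximate eigenfunction of the generator, and then compute characteristic functions.

\subsection{Corrected modes}

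Fix $\ell\ne0$ and $\sigma$. Let $k=2\pi\ell/L$, $\n=\ell/|\ell|$ and $B=B_k(\varphi_\sigma)$. Note that $B_k(\varphi)=\iota\varphi$. By \eqref{eq:Dform},
\begin{equation}\label{eq:diag}
\DD_\n(\varphi_\sigma,\varphi_{\sigma'})=D_\sigma\delta_{\sigma\sigma'}\qquad\text{whenever }c_\sigma=c_{\sigma'},
\end{equation}
with $D_\sigma$ as in \eqref{eq:rates}.

\begin{proposition}\label{prop:corr}
There are functions $\tilde B$ of wave number $k$ in the domain of $\cL$ such that, as $L\to\infty$,
\[
\|\tilde B-B\|\to0,\qquad\big\|\cL\tilde B-(ic_\sigma|k|-D_\sigma|k|^2)\tilde B\big\|=o(L^{-2}),
\]
and $\nabla\tilde B/(i|k|)\to\eta^{\varphi_\sigma}$ strongly.
\end{proposition}
\begin{proof}
Let $h=|k|^2(|k|^2+ic_\sigma|k|-\cL)^{-1}B$ and $\eta^L=\nabla h/(i|k|)$. By \eqref{eq:weak},
\begin{gather}
(|k|^2+ic_\sigma|k|)\la h,F\ra+i|k|\la\eta^L,\nabla F\ra+\la h,AF\ra=|k|^2\la B,F\ra,\label{eq:resk}\\
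\|h\|^2+\|\eta^L\|^2=\re\la B,h\ra .\label{eq:enk}
\end{gather}
In particular $\|h\|\le1$ and $\|\eta^L\|\le1$. The function $h$ has wave number $k$, so its mean is zero. Write
\[
h=B_k(\varphi^L)+i|k|\,u^L ,
\]
where $B_k(\varphi^L)$, with $\varphi^L\in\cI$, is the orthogonal projection of $h$ on the hydrodynamic modes. For $\varphi\in\cI$, (E1) gives
\[
\nabla B_k(\varphi)=L^{-d/2}(e^{ik\cdot x}-e^{ik\cdot x'})\big(\varphi(z_*)-\varphi(z)\big).
\]
So $\nabla B_k(\varphi)/(i|k|)\to b_\varphi$ strongly, by dominated convergence. Hence $u^L$ satisfies the hypotheses of Lemma~\ref{lem:compact}. Along a subsequence,
\[
\varphi^L\to\varphi,\qquad(1-\Pz)u^L_n\wto u_n,\qquad\eta^L\wto\eta=b_\varphi+\nabla u .
\]

$\diamond$ Step A ($|k|u^L_n\wto0$ for every $n$). This is clear for the part $(1-\Pz)u_n^L$, and hence for $n=1$. For $n\ge2$, the kernels $h_n=i|k|u^L_n$ are bounded, and any weak limit $H\in\cH_n$ does not depend on the marks. Let $g$ be a test kernel of order $n$ without marks, and take $F=\iota(Ag)$ in \eqref{eq:resk}. By \eqref{eq:Aiota}, in the limit
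\[
0=\la H,A^2g\ra=\Big\la H,\sum_j\Delta_{x_j}g\Big\ra .
\]
Thus $\sum_j|k_j|^2\hat H=0$, and $H=0$.

\smallskip
$\diamond$ Step B (the cell problem). Take $F=\iota f$ in \eqref{eq:resk}, with $f$ admissible. Then $F$ is orthogonal to the hydrodynamic modes, and
\[
\la B_k(\varphi^L),AF\ra=-\la AB_k(\varphi^L),F\ra=-i|k|\la w_{\varphi^L},f_1\ra .
\]
Dividing \eqref{eq:resk} by $i|k|$ and using \eqref{eq:Aiota}, we get
\[
\la\eta^L,\nabla F\ra+\la u^L,\iota(Af)\ra-\la w_{\varphi^L},f_1\ra
=-(|k|+ic_\sigma)\la|k|u^L,F\ra-\big\la|k|u^L,i\,\iota((\n\cdot\bar v)f)\big\ra .
\]
The right-hand side tends to zero by Step A. So $u$ solves the cell problem for $\varphi$, that is, $u=u^\varphi$.

\smallskip
$\diamond$ Step C (the amplitude). Take $F=B_k(\varphi_{\sigma'})$ in \eqref{eq:resk}. By \eqref{eq:euler}, $AF=ic_{\sigma'}|k|F+i|k|\,\iota w_{\varphi_{\sigma'}}$. Dividing by $|k|^2$ and using \eqref{eq:D}, we find
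\[
\Big(1+i\,\frac{c_\sigma-c_{\sigma'}}{|k|}\Big)\la\varphi^L,\varphi_{\sigma'}\ra+\DD_\n(\varphi,\varphi_{\sigma'})=\delta_{\sigma\sigma'}+o(1).
\]
If $c_{\sigma'}\ne c_\sigma$, this forces $\la\varphi,\varphi_{\sigma'}\ra=0$. For the remaining indices we use \eqref{eq:diag}. The result is
\[
\varphi=t_\sigma\varphi_\sigma,\qquad t_\sigma=(1+D_\sigma)^{-1}.
\]
The limit does not depend on the subsequence.

\smallskip
$\diamond$ Step D (strong convergence). We have $\liminf\|h\|^2\ge t_\sigma^2$. By \eqref{eq:Deta}, also $\liminf\|\eta^L\|^2\ge t_\sigma^2D_\sigma$. By \eqref{eq:enk}, the sum $\|h\|^2+\|\eta^L\|^2$ tends to $t_\sigma=t_\sigma^2(1+D_\sigma)$. So both norms converge to their lower bounds. Hence $\|h-t_\sigma B\|\to0$, and $\eta^L\to t_\sigma\eta^{\varphi_\sigma}$ strongly.

Put $\tilde B=h/t_\sigma$. The resolvent equation reads
\[
\cL\tilde B=(ic_\sigma|k|-D_\sigma|k|^2)\tilde B+(1+D_\sigma)|k|^2(\tilde B-B),
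\]
and all three assertions follow.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:LL}}\label{sec:proofLL}

Let $m=(\ell,\sigma)$ range over the modes with $\ell\in\mathbb K$. Write $B_m$ and $\tilde B_m$ for the mode and its correction, and put $\Lambda_m=ic_\sigma|k|-D_\sigma|k|^2$. All estimates below are uniform for times $0\le s\le t\le t_0L^2$, where $t_0$ is fixed.

\medskip
\noindent$\bullet$ (Proof of the first assertion.) By Duhamel's formula and Proposition~\ref{prop:corr},
\[
\|P_t\tilde B_m-e^{\Lambda_mt}\tilde B_m\|\le t\,\|\cL\tilde B_m-\Lambda_m\tilde B_m\|=o(1).
\]
Since $\|\tilde B_m-B_m\|\to0$, the same holds for $B_m$. This is assertion (i).

\medskip
\noindent$\bullet$ (Proof of the second assertion.) For coefficients $a_m$ in a bounded subset of $\mathbb C$, let
\[
G_s=\re\sum_ma_me^{\Lambda_ms}B_m,\qquad\tilde G_s=\re\sum_ma_me^{\Lambda_ms}\tilde B_m .
\]
The estimates are also uniform in these coefficients. For a form $G$ put
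\[
\Gamma[G]=\frac14\sum_{a\ne b}\psi_{ab}\int|G(e_{ab},\omega-p_a-p_b)|^2\,dq ,
\]
where $e_{ab}$ is the encounter of $a$ and $b$. By the Mecke formula and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Gamma}
\EE\,\Gamma[G]=\|G\|^2,\qquad\EE\big|\Gamma[G]-\Gamma[G']\big|\le\|G-G'\|\big(\|G\|+\|G'\|\big).
\end{equation}

$\diamond$ Step A (the jumps). We claim that
\begin{equation}\label{eq:LLN}
\EE\big|\Gamma[\nabla\tilde G_s]-\|\nabla\tilde G_s\|^2\big|=o(L^{-2}),\qquad
\int\EE\big[|\nabla\tilde G_s|^2\min(1,|\nabla\tilde G_s|)\big]\,dM=o(L^{-2}).
\end{equation}
Fix $\varepsilon>0$, and approximate each $\eta^{\varphi_\sigma}$ by a bounded local form of finite order. By Proposition~\ref{prop:corr} and \eqref{eq:strong}, for large $L$ the form $L\nabla\tilde G_s$ is within $\varepsilon$ of a form $G'$ with the following structure. It is the real part of a combination of copies of fixed bounded local forms, with bounded coefficients.

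Thus $G'$ vanishes unless $|x-x'|\le r_\varepsilon$, and it depends only on the agents within distance $r_\varepsilon$ of $x$. All moments of $L^{d/2}G'$ are bounded. So $\Gamma[G']$ is $L^{-d}$ times a sum over $O(L^d)$ cells of variables with bounded variance and a bounded range of dependence. Its variance is $O_\varepsilon(L^{-d})$. The first claim follows from \eqref{eq:Gamma} on letting $\varepsilon\to0$.

For the second claim, use
\[
|G|^2\min(1,|G|/L)\le4|G-G'|^2+8|G'|^3/L\qquad\text{with }G=L\nabla\tilde G_s ,
\]
together with $\int\EE|G'|^3dM=O_\varepsilon(L^{-d/2})$.

\smallskip
$\diamond$ Step B (conditional characteristic functions). Let
\[
\Phi_s=\exp\big(i\tilde G_s-V(s)\big),\qquad V(s)=\int_0^s\|\nabla\tilde G_r\|^2dr .
\]
For each fixed number of agents, $S$ is bounded and $A$ obeys the chain rule. Therefore
\[
(\cL-\partial_s)\Phi_s=\Phi_s\Big[i(\cL-\partial_s)\tilde G_s+V'(s)
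+\sum_{a<b}\psi_{ab}\int\big(e^{i\jump{\tilde G_s}_{ab}}-1-i\jump{\tilde G_s}_{ab}\big)dq\Big].
\]
The first term in the bracket is $o(L^{-2})$ in $L^1(\mu)$, by Proposition~\ref{prop:corr}. Next, for real $y$,
\[
|e^{iy}-1-iy+\tfrac12y^2|\le y^2\min(1,|y|).
\]
By \eqref{eq:LLN}, the last sum therefore equals $-V'(s)+o(L^{-2})$ in $L^1(\mu)$. Since $|\Phi_s|\le1$ and $P_t$ is a contraction in $L^1(\mu)$, Duhamel's formula gives $\|P_t\Phi_0-\Phi_t\|_{L^1}=o(1)$. Replacing $\tilde B_m$ by $B_m$, we obtain
\begin{equation}\label{eq:char}
\big\|P_te^{iG_0}-e^{iG_t-V(t)}\big\|_{L^1(\mu)}\longrightarrow0 .
\end{equation}

$\diamond$ Step C (identification). The exponential formula for Poisson sums and the orthonormality of the modes give
\[
\EE e^{iG_s}=\exp\Big(-\frac14\sum_m|a_me^{\Lambda_ms}|^2\Big)+o(1).
\]
So the modes are asymptotically independent standard complex Gaussian variables. Taking expectations in \eqref{eq:char} and using the invariance of $\mu$, we find
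\[
V(t)=\frac14\sum_m|a_m|^2\big(1-|e^{\Lambda_mt}|^2\big)+o(1).
\]
We now rescale time and absorb the acoustic phases into the $a_m$. By the Markov property, for $0\le s\le t\le t_0$, \eqref{eq:char} becomes
\begin{multline*}
\EE\Big[e^{i\re\sum_ma_mY^L_m(t)}\,\Big|\,\omega_r,\ r\le L^2s\Big]\\
=\exp\Big(i\re\sum_ma_me^{-\gamma_m(t-s)}Y_m^L(s)-\frac14\sum_m|a_m|^2\big(1-e^{-2\gamma_m(t-s)}\big)\Big)+o(1)
\end{multline*}
in $L^1$. The main term is the conditional characteristic function of the Ornstein--Uhlenbeck system in assertion (ii). Applying this formula successively at finitely many times, starting from the latest, gives the convergence of the joint characteristic functions. This completes the proof. \qed

\section{Conclusion}\label{sec:disc}

We have shown that moving agents with conservative thermomechanical exchanges have finite positive Green--Kubo coefficients in dimension $d\ge3$, and that their long waves follow the Landau--Lifshitz equations with these coefficients. The Einstein calibration of the microscopic noise thus produces the macroscopic fluctuation--dissipation relation, at any fixed density and encounter rate.

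Several questions remain open. The bound $\beta<2d$ makes the cost of a void sublinear in the number operator. We expect the theorems to hold for faster decay and for weights of finite range, but a proof would have to use the motion of the agents across voids. For exchanges that act continuously in time, the two-body operator $\nabla_2$ acquires unbounded velocity weights, which our estimates do not cover. Other directions are conservative forces, mixtures of different species, and the nonlinear incompressible Navier--Stokes--Fourier limit.

\appendix
\section{Proof of Lemma~\ref{lem:one}}\label{app}

\noindent(i) Fix $p_2,\dots,p_n$ and write $U(x,z)=u_n((x,z),p_2,\dots,p_n)$. Then $\nabla_1u_n=\jump H$, with $H(z,z')=U(x,z)+U(x',z')$. The function $\Pi H$ is symmetric in $(z,z')$. So $\|H-\Pi H\|^2$ is at least the squared norm of the antisymmetric part of $H$, which equals
\[
\tfrac12\|\delta_1U(x,\cdot)-\delta_1U(x',\cdot)\|^2 .
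\]
We apply (E3), keep only the pairs with $|x-x'|\le1$, and use Parseval's identity with the bound $\int_{|y|\le1}|1-e^{ik\cdot y}|^2dy\ge c'\vartheta(k)$.

\medskip
\noindent(ii) We first prove that
\begin{equation}\label{eq:gap}
\big\|(1-\Pi)\big(g(z)+g(z')\big)\big\|^2\ge c'\|g\|^2\qquad\text{for }g\perp\cI .
\end{equation}
Let $\mathsf Tg=\Pi[g(z)]$. For $g$ of mean zero, the left-hand side equals $2\|g\|^2-4\|\mathsf Tg\|^2$.

We check that $\mathsf T$ is compact. In the variables $\xi=(v,E)$, the law $\m$ has a density $\pi(\xi)$ proportional to $e^{-E}I^\alpha$. By scaling, the density $\pi*\pi$ of $\xi+\xi'$ is proportional to
\[
e^{-E-E'}r^{2\alpha+1+d/2},\qquad r=I+I'+\tfrac14|v-v'|^2 .
\]
The squared Hilbert--Schmidt norm of $\mathsf T$ is therefore
\[
\iint\frac{\pi(\xi)\pi(\xi')^2}{(\pi*\pi)(\xi+\xi')}\,d\xi\,d\xi'
=C\int e^{-E'}(I')^{2\alpha}\int\frac{I^\alpha\,dv\,dI}{r^{2\alpha+1+d/2}}\;dv'\,dI' .
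\]
Since $\alpha>0$, the inner integral is finite, and by scaling it equals $C(I')^{-\alpha}$. So the whole integral is finite.

It remains to find the null space of the quadratic form. Suppose that $g(\xi)+g(\xi')$ is almost everywhere a function of $\xi+\xi'$. Applying $\partial_\xi-\partial_{\xi'}$ in the sense of distributions shows that $g$ has a constant gradient on the convex set $\{E>|v|^2/2\}$. Hence $g\in\cI$. Together with compactness, this proves \eqref{eq:gap}.

For $u_1=L^{-d/2}e^{ik\cdot x}g$ we have
\[
|\nabla_1u_1|=L^{-d/2}\big|\jump{g(z)+e^{ik\cdot(x'-x)}g(z')}\big| .
\]
Keeping only $|x-x'|\le1$ and using (E3) and \eqref{eq:gap}, we get $\|\nabla_1u_1\|^2\ge(c'-C|k|^2)\|g\|^2$. This proves (ii).

\medskip
\noindent(iii) Split $g$ into the frequencies $|k|>1$ and $|k|\le1$. The first part is bounded in $L^2$ by Parseval's identity. The second part is bounded in $L^\infty$ by the Cauchy--Schwarz inequality, because
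\[
L^{-d}\sum_{|k|\le1}(|k|^2+L^{-2})^{-1}\le C\qquad\text{for }d\ge3 .
\]
On $\R^d$ we use $\int_{|k|\le1}|k|^{-2}dk<\infty$ instead. \qed

\begin{thebibliography}{99}
\bibitem{AW} B. J. Alder and T. E. Wainwright, Decay of the velocity autocorrelation function, \emph{Phys. Rev. A} 1 (1970), 18--21.
\bibitem{BEM} O. Benois, R. Esposito and R. Marra, Equilibrium fluctuations for lattice gases, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 39 (2003), 743--777.
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond and S. Simonella, Dynamics of dilute gases at equilibrium: from the atomistic description to fluctuating hydrodynamics, arXiv:2210.11812.
\bibitem{BM} J. Bonet Avalos and A. D. Mackie, Dissipative particle dynamics with energy conservation, \emph{Europhys. Lett.} 40 (1997), 141--146.
\bibitem{CLO} C.-C. Chang, C. Landim and S. Olla, Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\ge3$, \emph{Probab. Theory Related Fields} 119 (2001), 381--409.
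\bibitem{CS} F. Cucker and S. Smale, Emergent behavior in flocks, \emph{IEEE Trans. Automat. Control} 52 (2007), 852--862.
\bibitem{DHM} Y. Deng, Z. Hani and X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.
\bibitem{Espanol} P. Espa\~nol, Dissipative particle dynamics with energy conservation, \emph{Europhys. Lett.} 40 (1997), 631--636.
\bibitem{EMY} R. Esposito, R. Marra and H.-T. Yau, Navier--Stokes equations for stochastic particle systems on the lattice, \emph{Comm. Math. Phys.} 182 (1996), 395--456.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{HHRY} S.-Y. Ha, R. Hu, T. Ruggeri and X. Yang, On the stochastic thermomechanical Cucker--Smale model with structure preserving noises, arXiv:2611.40613.
\bibitem{HR} S.-Y. Ha and T. Ruggeri, Emergent dynamics of a thermodynamically consistent particle model, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 1397--1425.
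\bibitem{KLO} T. Komorowski, C. Landim and S. Olla, \emph{Fluctuations in Markov Processes}, Springer, 2012.
\bibitem{LL} L. D. Landau and E. M. Lifshitz, \emph{Fluid Mechanics}, Pergamon, 1959.
\bibitem{LRY} C. Landim, J. A. Ram\'irez and H.-T. Yau, Superdiffusivity of two dimensional lattice gas models, \emph{J. Stat. Phys.} 119 (2005), 963--995.
\bibitem{LY} C. Landim and H.-T. Yau, Fluctuation--dissipation equation of asymmetric simple exclusion processes, \emph{Probab. Theory Related Fields} 108 (1997), 321--356.
\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson Process}, Cambridge University Press, 2018.
\bibitem{OT} S. Olla and C. Tremoulet, Equilibrium fluctuations for interacting Ornstein--Uhlenbeck particles, \emph{Comm. Math. Phys.} 233 (2003), 463--491.
\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau, Hydrodynamical limit for a Hamiltonian system with weak noise, \emph{Comm. Math. Phys.} 155 (1993), 523--560.
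\bibitem{QY} J. Quastel and H.-T. Yau, Lattice gases, large deviations, and the incompressible Navier--Stokes equations, \emph{Ann. of Math.} 148 (1998), 51--108.
\bibitem{SVY} S. Sethuraman, S. R. S. Varadhan and H.-T. Yau, Diffusive limit of a tagged particle in asymmetric simple exclusion processes, \emph{Comm. Pure Appl. Math.} 53 (2000), 972--1006.
\bibitem{Spohn} H. Spohn, \emph{Large Scale Dynamics of Interacting Particles}, Springer, 1991.
\bibitem{TonerTu} J. Toner and Y. Tu, Long-range order in a two-dimensional dynamical XY model: how birds fly together, \emph{Phys. Rev. Lett.} 75 (1995), 4326--4329.
\bibitem{Vicsek} T. Vicsek, A. Czir\'ok, E. Ben-Jacob, I. Cohen and O. Shochet, Novel type of phase transition in a system of self-driven particles, \emph{Phys. Rev. Lett.} 75 (1995), 1226--1229.
\end{thebibliography}

\end{document}
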